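\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bn}{\mathbf n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}

\title{Poisson and Gaussian laws for primes in short intervals in cyclotomic fields}
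\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the number field analog of the conjectures of Gallagher and of Montgomery and Soundararajan on primes in short intervals, for which de la Bret\`eche and Kuperberg obtained lower bounds on weighted even moments. Assuming only GRH for Dirichlet $L$-functions, we prove asymptotic formulas for all the unweighted moments in almost all cyclotomic fields, for intervals whose length is a fixed or slowly growing multiple of the mean spacing. In particular, the primes $p\equiv1\pmod q$ obey the Poisson law for almost all $q$. No form of the Hardy--Littlewood conjecture is assumed, and there is no average over residue classes. The Gaussian lower bounds on the even moments hold unconditionally.
\end{abstract}

\maketitle

\section{Introduction}

Gallagher \cite{Ga} deduced from the Hardy--Littlewood conjectures that the number of primes in $(x,x+\lambda\log X]$, for $x$ chosen at random in $[X,2X]$, is asymptotically Poisson with mean $\lambda$. For longer intervals, Montgomery and Soundararajan \cite{MS} extended the conjecture of Goldston and Montgomery \cite{GM} on the variance, predicting that
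\[
\frac1X\int_X^{2X}\big(\psi(x+h)-\psi(x)-h\big)^n\dd x=(\mu_n+o(1))\big(h\log(X/h)\big)^{n/2},
\]
where $\mu_n$ is the $n$th moment of a standard Gaussian.

Kuperberg, Rodgers and Roditty-Gershon \cite{KRR} carried the question of the variance over to prime elements of a number field $K$. De la Bret\`eche and Kuperberg \cite{BK} then considered prime ideals with norm in a short interval. Let $n_K=[K:\Q]$, let $\psi_K(x):=\sum_{N\mathfrak n\le x}\Lambda_K(\mathfrak n)$, and put
\[
M_{n,K}(X,h):=\frac1X\int_X^{2X}\big(\psi_K(x+h)-\psi_K(x)-h\big)^n\dd x .
\]
For abelian $K$, the prediction that emerges from \cite{BK} is
\begin{equation}\label{eq:conj}
M_{n,K}(X,h)=(\mu_n+o(1))\big(n_Kh\log(X/h)\big)^{n/2}.
\end{equation}

The evidence for such predictions is mainly of two kinds. First, they can be derived from strong forms of the Hardy--Littlewood conjectures, as in \cite{Ga,MS} and more recently \cite{Jh,Le}. Second, there are lower bounds. Following de la Bret\`eche and Fiorilli \cite{BF}, it is shown in \cite{BK}, under GRH and Artin's conjecture, that a smoothed and logarithmically averaged $2m$th moment is at least its Gaussian value. For $m\ge2$ this requires $X/h$ to be smaller than about $(\log X)^{1/(m-1)}$. For a single arithmetic progression, Goldston and Y\i ld\i r\i m \cite{GY} obtained under GRH a lower bound on the variance within a constant factor of the conjectured value. These methods discard nonnegative terms, and they do not determine the distribution. Limit laws are known for prime values of polynomials whose coefficients are all random \cite{KWX}, but there the average over the constant term supplies a free additive variable.

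The goal of this work is to determine the distribution, and all its moments, for almost all cyclotomic fields $K=\Q(\zeta_q)$. Here $n_K=\varphi(q)$, and $\psi_K$ essentially counts the primes in the single class $1\pmod q$. For an interval $I$, write
\[
\cN_q(x;I):=\#\Big\{p\equiv1\ (\mathrm{mod}\ q):\ \frac{p-x}{\varphi(q)\log X}\in I\Big\}.
\]
A statement holds for \emph{almost all} $q\le Q$ if it holds uniformly outside a set, which may depend on $X$, with reciprocal sum $o(\log Q)$. We mostly work in the range
\begin{equation}\label{eq:range}
\exp\big((\log\log X)^{1000}\big)\le Q\le\exp\big((\log X)^{1/3}\big).
\end{equation}

\begin{theorem}\label{thm:main}
Assume GRH for Dirichlet $L$-functions. Let $X\to\infty$, let $Q$ satisfy \eqref{eq:range}, and let $x$ be uniform in $[X,2X]$. The following statements hold for almost all $q\le Q$, with $K=\Q(\zeta_q)$ and $h=\lambda n_K\log X$.
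\begin{enumerate}[(i)]
\item For fixed disjoint bounded intervals $I_1,\dots,I_m$, the variables $\cN_q(x;I_i)$ converge in law to independent Poisson variables with means $|I_i|$.
\item For fixed $\lambda>0$ and $n\ge1$,
\[
M_{n,K}(X,h)=(\mu_n(\lambda)+o(1))\big(n_Kh\log(X/h)\big)^{n/2},
\]
where $\mu_n(\lambda)$ is the $n$th moment of $(P-\lambda)/\sqrt\lambda$ for a Poisson variable $P$ of mean $\lambda$.
\item If $\lambda\to\infty$ sufficiently slowly, then \eqref{eq:conj} holds for every fixed $n\ge1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:gaps}
Under the same hypotheses, fix $\lambda>0$. For almost all $q\le Q$, the proportion of gaps exceeding $\lambda\varphi(q)\log X$ between consecutive primes $p\equiv1\pmod q$ in $[X,2X]$ is $\e^{-\lambda}+o(1)$.
\end{corollary}

Even the law of large numbers is nontrivial at this scale. Under GRH, Prachar's extension \cite{Pr} of Selberg's theorem gives $\psi_K(x+h)-\psi_K(x)\sim h$ for almost all $x$ once $h/(n_K\log X)^2\to\infty$. For almost all $q$ we replace the exponent $2$ by $1$, which is optimal.

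\begin{theorem}\label{thm:pnt}
Assume GRH for Dirichlet $L$-functions and \eqref{eq:range}. Let $\lambda\to\infty$ with $\lambda\le X^{1/4}$, and let $K$ and $h$ be as above. For almost all $q\le Q$, we have $\psi_K(x+h)-\psi_K(x)\sim h$ for all $x\in[X,2X]$ outside a set of measure $o(X)$.
\end{theorem}

The lower bounds require no hypothesis, and hold in a wider range.

\begin{theorem}\label{thm:lower}
Let $Q\to\infty$ with $Q\le X^{1/3}$, and let $\lambda\to\infty$ sufficiently slowly. For fixed $m\ge1$ and almost all $q\le Q$, with $K$ and $h$ as above,
\[
M_{2m,K}(X,h)\ge(\mu_{2m}+o(1))(n_Kh\log X)^m .
\]
\end{theorem}

These results do not prove \eqref{eq:conj} in full. The field varies with $X$, so nothing follows for $K=\Q$. We have no explicit rate for $\lambda$ in Theorems \ref{thm:main}(iii) and \ref{thm:lower}, and we do not treat nonabelian fields. GRH is needed only for Lemma \ref{lem:grh} and for the prime number theorem in progressions. A proof of GRH for Dirichlet $L$-functions has been announced (see \cite{Li}, which follows a construction of Alp\"oge); we keep it as a hypothesis.

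The proof rests on the fact that a prime $p$ splits in many cyclotomic fields, one for each divisor of $p-1$. A typical $q\le y$ has $\log\log y$ prime factors. A typical multiple of it has twice as many prime factors below $y$, and they generate about $(\log y)^{\log4}$ divisors. The inequality $\log4>1$ is used twice. In Section \ref{sec:flat} we show that non-Poisson correlations in most fields would allow a small sample of the primes to predict the others too well to be consistent with the upper bound sieve. This gives the Poisson law up to an unknown local density. In Section \ref{sec:bridge} we show that if this density is $1$ on intervals containing $\exp(W^c)$ primes, then it is close to $1$ on intervals containing $W$ primes. Section \ref{sec:long} starts the resulting induction with a bilinear estimate.

Several ideas come from elsewhere. The divisor estimate in Section \ref{sec:flat} follows Maier and Tenenbaum \cite{MT}, and the sampling argument is akin to that of Katz and Trevisan \cite{KT}. Removing a divisibility condition on average, as in Section \ref{sec:bridge}, goes back to Tao \cite{Ta}, Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pi}. The treatment of bilinear sums for shifted primes by means of graphs, as in Section \ref{sec:long}, was suggested by \cite{OA}. No result from these papers is used.

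\section{Background and notation for cyclotomic fields}\label{sec:background}

The letters $p,\ell$ denote primes, and $\omega(n)$ is the number of distinct prime factors of $n$. For $K=\Q(\zeta_q)$, the sum of $\Lambda_K(\mathfrak n)$ over the ideals of norm $n$ is $\varphi(q)\Lambda(n)\one_{n\equiv1\,(q)}$ if $(n,q)=1$, and it is always at most $\varphi(q)\Lambda(n)$. Thus, for $q\le X^{1/3}$ and $h=\lambda\varphi(q)\log X\le X^{2/5}$,
\begin{equation}\label{eq:psi-N}
\frac{\psi_K(x+h)-\psi_K(x)}{\varphi(q)\log X}=\cN_q(x;(0,\lambda])\Big(1+O\Big(\frac1{\log X}\Big)\Big)+\mathcal R(x).
\end{equation}
Here $\mathcal R(x)\ll(\lambda+1)\log X$ comes from proper prime powers, and vanishes outside a proportion $O(X^{-1/10})$ of $[X,2X]$.

Write $\E_x$ for the mean over $[X,2X]$, and $\E_q$ for the mean over $q\le Q$ with weights proportional to $1/q$. Since $\E_q\one_{b\mid q}\le1/b$, we have
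\begin{equation}\label{eq:typical}
\E_q\frac q{\varphi(q)}\ll1,\qquad \E_q2^{\omega(q)}\ll\log Q,\qquad \E_q\,q_w^{1/\log w}\ll1,
\end{equation}
where $q_w$ is the $w$-smooth part of $q$ and $w\ge100$.

A \emph{step function} is a finite linear combination of indicator functions of bounded intervals. For step functions $f_1,\dots,f_k$, define the correlation
\[
\rho_q(f_1,\dots,f_k):=\E_x\sum_{\substack{p_1,\dots,p_k\equiv1\,(q)\\ \text{distinct}}}\ \prod_{i=1}^kf_i\Big(\frac{p_i-x}{\varphi(q)\log X}\Big).
\]
We measure equidistribution by
\[
\cD(q,h):=\E_x\Big|\frac{\varphi(q)\log X}{h}\big(\pi(x+h;q,1)-\pi(x;q,1)\big)-1\Big|,\qquad E(W):=\E_q\,\cD(q,Wq\log X).
\]
The Brun--Titchmarsh inequality on $[X,3X]$, and subdivision of the longer interval, give
\begin{equation}\label{eq:mono}
\cD(q,h)\ll1,\qquad \cD(q,h')\le\cD(q,h)+O\big(h/h'+X^{-1/2}\big)\qquad(q\le h\le h'\le X^{1/3}).
\end{equation}

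For matrices, $\|\cdot\|$ is the operator norm and $\preceq$ is the semidefinite order. We often use Schur's test: $\|A\|^2$ is at most the largest absolute row sum times the largest absolute column sum.

\section{Sieve bounds and auxiliary estimates}\label{sec:aux}

Let $\cP$ be a finite set of odd primes. We identify a subset of $\cP$ with the product of its elements. Let $\fm$ be the law of the random subset containing each $\ell$ independently with probability $1/(\ell-1)$. For $q_0$ coprime to $\cP$, consider the random set of marked points
\begin{equation}\label{eq:marked}
\Big\{\Big(\frac{p-x}{\varphi(q_0)\log X},\ \{\ell\in\cP:\ell\mid p-1\}\Big):\ p\equiv1\ (\mathrm{mod}\ q_0)\Big\}\subset\R\times2^{\cP}.
\end{equation}

\begin{lemma}\label{lem:sieve}
Fix $\cP$, bounded intervals $I_1,\dots,I_k$, and $\nu_1,\dots,\nu_k\subset\cP$. Uniformly for $q_0\le X^{1/3}$, the expected number of $k$-tuples of distinct points of \eqref{eq:marked} in $\prod_i(I_i\times\{\nu_i\})$ is at most $(3k)^k\prod_i|I_i|\fm(\nu_i)+o(1)$.
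\end{lemma}

\begin{proof}
Let $P=\prod_{\ell\in\cP}\ell$, and fix the class of the $i$th prime modulo $P$ in one of $\varphi(P)\fm(\nu_i)$ ways. Write this prime as $q_0(Pn+h_i)+1$, where $n=\lfloor x/(q_0P)\rfloor$. Then $h_i$ lies in a progression of difference $P$ with $|I_i|\varphi(q_0)\log X/(q_0P)+O(1)$ terms. By the upper bound sieve \cite[Theorem 5.7]{HaR}, for distinct $h_i$ the proportion of $n$ giving $k$ primes is at most
\[
(2^kk!+o(1))\,\mathfrak S(\mathbf h)\Big(\frac{q_0P}{\varphi(q_0P)\log(X/q_0)}\Big)^k,\qquad
\mathfrak S(\mathbf h):=\prod_{p\nmid q_0P}\frac{1-\#\{h_i\bmod p\}/p}{(1-1/p)^k}.
\]
It remains to see, as in \cite{Ga}, that $\mathfrak S$ has mean at most $1+o(1)$. For large fixed $w$, the product over $p\le w$ is $O((\log w)^k)$ and has mean $1+o(1)$ by periodicity. The remaining product is at most $\prod(1-1/p)^{-k}$, taken over the $p>w$ dividing some $h_i-h_j$ with $i\ne j$. This last product is at least $1$, and by H\"older's inequality its mean is $1+O(1/w)+o(1)$. Let $w\to\infty$.
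\end{proof}

We use the fundamental lemma with explicit dependence on the dimension \cite[Lemma 6.8]{FI}.

\begin{lemma}\label{lem:fundamental}
Let $\kappa\ge1$, $z\ge2$ and $s\ge9\kappa+1$. There are weights $|\lambda^\pm_b|\le1$, supported on squarefree $b\le z^s$ composed of primes $p<z$, such that
\[
\sum_{b\mid n}\lambda_b^-\le\one_{p\mid n\Rightarrow p\ge z}\le\sum_{b\mid n}\lambda_b^+ .
\]
If $g$ is multiplicative, $0\le g(p)<1$, and $\prod_{v\le p<v'}(1-g(p))^{-1}\le K_0(\log v'/\log v)^\kappa$ for $2\le v<v'\le z$, then
\[
\sum_b\lambda_b^\pm g(b)=\big(1+O(\e^{9\kappa-s}K_0^{10})\big)\prod_{p<z}(1-g(p)),
\]
with an absolute implied constant.
\end{lemma}

Next we record a concentration inequality for random matrices.

\begin{lemma}\label{lem:matrix}
Let $Z$ be a real symmetric $N\times N$ matrix depending on finitely many independent, finitely valued random variables. Let $\E_i$ average over the $i$th variable, and put $Z_i^\circ:=Z-\E_iZ$. There is an absolute constant $C$ such that, for $r\ge\max(2,\log N)$,
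\[
\E\|Z-\E Z\|^r\le(Cr^2)^r\Big(\E\Big\|\sum_i\E_i\big[(Z_i^\circ)^2\big]\Big\|^{r/2}+\sum_i\E\|Z_i^\circ\|^r\Big).
\]
\end{lemma}

\begin{proof}
Write $\|A\|_r=(\E\tr|A|^r)^{1/r}$, and let $\mathcal F_i$ be generated by the first $i$ variables. The noncommutative Burkholder inequality \cite{JX1}, with the constant from \cite[Theorem 4.1]{Ra}, states that symmetric martingale differences $D_i$ satisfy
\[
\Big\|\sum_iD_i\Big\|_r\ll r\Big\|\sum_i\E[D_i^2\mid\mathcal F_{i-1}]\Big\|_{r/2}^{1/2}+r\Big(\sum_i\|D_i\|_r^r\Big)^{1/r}.
\]
Junge's dual Doob inequality \cite[Theorems $4'$ and 6]{JX2} states that $\|\sum_i\E[A_i\mid\mathcal F_{i-1}]\|_{r/2}\ll r^2\|\sum_iA_i\|_{r/2}$ whenever $A_i\succeq0$. Take $D_i=\E[Z_i^\circ\mid\mathcal F_i]$ and $A_i=\E_i[(Z_i^\circ)^2]$. Then $\sum_iD_i=Z-\E Z$. By Jensen's inequality, $\|D_i\|_r\le\|Z_i^\circ\|_r$ and $\E[D_i^2\mid\mathcal F_{i-1}]\preceq\E[A_i\mid\mathcal F_{i-1}]$. Finally, $N^{1/r}\le\e$.
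\end{proof}

Put $\fL:=\log\log X$, and write $A\lesssim B$ for $|A|\le\exp(O(\fL^2))B$. A \emph{box of order $k$}, where $1\le k\le2\fL$, is a Dirichlet convolution $f$ of the indicator functions of the primes in $(M_i,2M_i]$, $1\le i\le k$, with
\[
M_i\ge X^{1/(2\fL)},\qquad 2^{-k}X\le M_1\cdots M_k\le3X .
\]
Let $\tilde f(u)\dd u$ be the multiplicative convolution of the measures $\one_{(M_i,2M_i]}(u)\dd u/\log u$.

\begin{lemma}\label{lem:grh}
Assume GRH. For a box $f$ and $1\le q,h\le\exp(\sqrt{\log X})$,
\[
\sum_{\substack{a\bmod q\\(a,q)=1}}\int_\R\Big|\sum_{\substack{x<n\le x+h\\ n\equiv a\,(q)}}f(n)-\frac1{\varphi(q)}\int_x^{x+h}\tilde f\Big|^2\dd x\lesssim Xh .
\]
\end{lemma}

\begin{proof}
By orthogonality, it suffices to show that $\int|\sigma(x,x+h]|^2\dd x\lesssim Xh$ for each measure $\sigma=\sum_nf(n)\chi(n)\delta_n-\one_{\chi=\chi_0}\tilde f(u)\dd u$, with $\chi$ a character modulo $q$. Under GRH,
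\[
\sum_{M_i<p\le2M_i}\chi(p)p^{it}=\one_{\chi=\chi_0}\int_{M_i}^{2M_i}\frac{u^{it}\dd u}{\log u}+O\big(M_i^{1/2}\log^2(X+|t|)\big),
\]
and the integral is $O(M_i/(1+|t|))$. Multiplying out gives
\[
\int u^{it}\dd\sigma(u)\lesssim\Big(X^{1/2}+\frac{X^{1-1/(4\fL)}}{1+|t|}\Big)\log^{2k}(X+|t|).
\]
By Plancherel's theorem, $\int|\sigma(x,x\e^\theta]|^2\dd x/x\lesssim h$ for $0<\theta\lesssim h/X$. Following Saffari and Vaughan \cite{SV}, average the identity $\sigma(x,x+h]=\sigma(x,x+v]-\sigma(x+h,x+v]$ over $2h\le v\le3h$ to get
\[
\int|\sigma(x,x+h]|^2\dd x\ll\frac1h\int\!\!\int_h^{3h}|\sigma(x,x+v]|^2\dd v\dd x .
\]
The substitution $x+v=x\e^\theta$ finishes the proof.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

We need three lemmas, which are proved in Sections \ref{sec:flat}, \ref{sec:bridge} and \ref{sec:long} respectively. The first two are unconditional.

\begin{lemma}\label{lem:flat}
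Let $Q\to\infty$ with $Q\le X^{1/3}$. If $f_1,\dots,f_k$ are fixed step functions and $\int f_1=0$, then $\E_q|\rho_q(f_1,\dots,f_k)|\to0$.
\end{lemma}

\begin{lemma}\label{lem:bridge}
There are absolute constants $A,c,\cL_0>0$ such that, under \eqref{eq:range} and for $\cL_0\le\cL\le\fL^{500}$,
\[
E(\cL^A)\ll\cL^{-c}+\cL\,E\big(\exp(\tfrac12\cL^{1/100})\big).
\]
\end{lemma}

\begin{lemma}\label{lem:long}
Under GRH and \eqref{eq:range}, we have $E\big(\exp(\tfrac12\fL^5)\big)\ll(\log X)^{-1/20}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:pnt}]
Let $C$ be the implied constant in Lemma \ref{lem:bridge}. Put $\cL_1=\fL^{500}$ and $\cL_{i+1}=(2A\log\cL_i)^{100}$. Lemmas \ref{lem:bridge} and \ref{lem:long} give $E(\cL_1^A)\le2C\cL_1^{-c}$. As long as $\cL_i$ exceeds a suitable absolute constant, induction gives
\[
E(\cL_{i+1}^A)\le C\cL_{i+1}^{-c}+2C^2\cL_{i+1}\cL_i^{-c}\le2C\cL_{i+1}^{-c}.
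\]
For large $\lambda$, take the first $i$ with $\cL_i^A\le\sqrt\lambda$. Then either $i=1$ or $\cL_i\ge\log\lambda$. By \eqref{eq:typical}, we have $q/\varphi(q)\le\lambda^{1/4}$ with probability $1-O(\lambda^{-1/4})$. Hence \eqref{eq:mono} yields
\begin{equation}\label{eq:lln}
\E_q\,\cD(q,\lambda\varphi(q)\log X)\ll(\log\lambda)^{-c}+\fL^{-c}.
\end{equation}
The theorem follows from Markov's inequality and \eqref{eq:psi-N}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:gaps}]
Fix $W\ge1$ and let $u_W=\one_{(0,W]}/W$. Since $\rho_q$ is symmetric and multilinear, $k$ applications of Lemma \ref{lem:flat} give
\begin{equation}\label{eq:flat}
\E_q\Big|\rho_q(f_1,\dots,f_k)-\rho_q(u_W,\dots,u_W)\prod_i\int f_i\Big|\to0 .
\end{equation}
By Lemma \ref{lem:sieve} with $\cP=\emptyset$, each moment of $V=\cN_q(x;(0,W])/W$ is bounded independently of $W$ once $X$ is large. Thus $\rho_q(u_W,\dots,u_W)=\E_xV^k+O_k(1/W)$, and by Cauchy--Schwarz $\E_x|V^k-1|\ll_k(\E_x|V-1|)^{1/2}$. Apply \eqref{eq:lln}, and let first $X$ and then $W$ tend to infinity. We obtain
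\[
\E_q\Big|\rho_q(f_1,\dots,f_k)-\prod_i\int f_i\Big|\to0 .
\]
By a diagonal argument, for almost all $q$ all joint factorial moments of the $\cN_q(x;I_i)$ tend to those of independent Poisson variables. This proves (i). Part (ii) follows from \eqref{eq:psi-N}, since $\log(X/h)\sim\log X$. By monotonicity of the factorial moments, the convergence is locally uniform in $\lambda$. As $\mu_n(\lambda)\to\mu_n$ when $\lambda\to\infty$, another diagonal argument gives (iii).

For the corollary, let $g$ run through the gaps, divided by $\varphi(q)\log X$. The mean of $\max(g-\lambda,0)$ differs by $o(1)$ from the probability that $\cN_q(x;(0,\lambda])=0$, and so it tends to $\e^{-\lambda}$. These means are convex functions of $\lambda$, so their one-sided derivatives converge too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The relation \eqref{eq:flat} is unconditional. It shows that, for almost all $q$ and all fixed $k$ and $\lambda$, the $k$th factorial moment of $\cN_q(x;(0,\lambda])$ is $m_k\lambda^k+o(1)$, where $m_k=\rho_q(u_1,\dots,u_1)\ll_k1$. Along any sequence of such pairs $(q,X)$, pass to a subsequence on which every $m_k$ converges. Letting $\lambda\to\infty$, we see that the limits are the moments of a random variable $I\ge0$. For fixed $\lambda$, the moments of $\cN_q(x;(0,\lambda])$ therefore tend to those of a Poisson variable with random mean $\lambda I$.

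If $P_t$ is Poisson with mean $t$, then
\[
\inf_{t\ge0}\E(P_t-\lambda)^{2m}\ge(\mu_{2m}+o(1))\lambda^m\qquad(\lambda\to\infty).
\]
For $|t-\lambda|>\mu_{2m}\sqrt\lambda$ this is Jensen's inequality. Otherwise it follows from the central limit theorem, since translating a centered Gaussian increases its even moments. Now use \eqref{eq:psi-N} and a diagonal argument.
\end{proof}

\section{Proof of Lemma \ref{lem:flat}}\label{sec:flat}

We equip $\R\times2^\cP$ with the measure $\mathrm dt\otimes\fm$. Call a point process $\Pi$ on this space \emph{dominated} if its law is invariant under translations of $\R$ and, for every $m$, its $m$th factorial moment measure is at most $(3m)^m(\mathrm dt\otimes\fm)^{\otimes m}$. For $d\subset\cP$, let $\Pi_d$ be the set of points $(t,\nu)\in\Pi$ with $d\mid\nu$; note that $\fm(d\mid\nu)=1/\varphi(d)$. Put
\[
Z:=\sum_{d\subset\cP}\frac1{\varphi(d)},\qquad \rho^\Pi_d:=\E\sum_{\substack{(t_i,\nu_i)\in\Pi_d\\ \text{distinct}}}\ \prod_{i=1}^kf_i\Big(\frac{t_i}{\varphi(d)}\Big).
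\]
We shall show that for every $\varepsilon>0$ there is a finite set $\cP$ of primes exceeding $1/\varepsilon$ such that every dominated process satisfies
\begin{equation}\label{eq:abstract}
\frac1Z\sum_{d\subset\cP}\frac{|\rho_d^\Pi|}{\varphi(d)}\ll\varepsilon .
\end{equation}

This implies the lemma. Indeed $\rho_q\ll1$ by Lemma \ref{lem:sieve}, so the $q$ divisible by the square of a prime of $\cP$ contribute $O(\varepsilon)$. Write the others as $q_0d$, with $q_0$ coprime to $\cP$. The sum of $1/q_0$ over such $q_0\le Q$ is $(1+o(1))Z^{-1}\log Q$. So it suffices to bound $Z^{-1}\sum_d|\rho_{q_0d}|/\varphi(d)$ for the worst $q_0=q_0(X)$. By Lemma \ref{lem:sieve}, the processes \eqref{eq:marked} are tight, their subsequential limits $\Pi$ are dominated, and $\rho_{q_0d}\to\rho_d^\Pi$ by uniform integrability.

\emph{Step 1: Haar functions.} Translating all the $f_i$, we may assume that $f_1$ is supported in $[0,\infty)$. The functions $f_1(\theta t)$, $1\le\theta\le2$, can then be approximated in $L^1$, uniformly in $\theta$, by bounded combinations of finitely many Haar functions. By domination, the error in $\rho^\Pi_d$ is bounded by a multiple of the $L^1$ error. So it suffices to treat a single Haar function, whose support we translate so that it starts at $0$.

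Averaging over translates by multiples of the length of this support leads to the following problem. Let $C$ be fixed. Let $s(d)$ be integers with $|s(d)-\log_2\varphi(d)|\le C$, let $|\sigma_d|\le1$, and let $f_{i,d}$ be bounded by $1$ and supported in $|t|\le C\varphi(d)$. Let $H_s(t)$ equal $1$ on the left half, and $-1$ on the right half, of each dyadic interval of length $2^s$. Put
\[
b_d(t;\Pi):=\sigma_d\sum_{\substack{(t_2,\nu_2),\dots,(t_k,\nu_k)\in\Pi_d\\ \text{distinct}}}\ \prod_{i=2}^kf_{i,d}\big(t_i-2^{s(d)}\lfloor2^{-s(d)}t\rfloor\big),\qquad
\bE[G]:=\frac1{ZY}\,\E\sum_{\substack{\xi=(t,\nu)\in\Pi\\0\le t<Y}}\ \sum_{d\mid\nu}G .
\]
Given $\varepsilon>0$, we must find $\cP$ for which
\begin{equation}\label{eq:T}
\bE\big[H_{s(d)}(t)\,b_d(t;\Pi\setminus\xi)\big]\ll\varepsilon .
\end{equation}
Here $Y$ is any power of $2$ divisible by all the $2^{s(d)}$ that occur; its choice does not affect the left side. Implied constants now depend only on $C$ and $k$, unless indicated.

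We have $|b_d|\le N_d^{k-1}$, where $N_d$ counts the points of $\Pi_d\setminus\xi$ within $(C+2^C)\varphi(d)$ of $t$. By domination, for every function $G(d,\nu)\ge0$,
\begin{equation}\label{eq:basic}
\bE\big[G(d,\nu)(1+N_d)^{k-1}\big]\ll\E^*G,
\end{equation}
where $\E^*$ refers to the probability $\mathbb P^*(d,\nu)=\fm(\nu)/Z$ on pairs $d\mid\nu$. Under $\mathbb P^*$, each $\ell$ divides $\nu$ independently with probability $2/\ell$, and $d$ is a uniformly chosen divisor of $\nu$.

\emph{Step 2: choice of $\cP$.} Put
\[
B=\varepsilon^{-2},\qquad\gamma=\frac{\varepsilon^2}{4B^3},\qquad j=\Big\lceil\frac{20B^2}{\gamma\varepsilon}\Big\rceil .
\]
For large $z$, let $w=\exp((\log z)^{1/100})$, let $\cS(z)$ be the set of primes in $(w,z]$, and let $\cT(z)$ be the set of primes in $(z^B,z^{2B}]$. We take $\cP$ to be the union of $J$ disjoint \emph{levels} $\cS(z_i)\cup\cT(z_i)$, with all $z_i$ large in terms of $\varepsilon$.

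Let $\mathcal E_i$ be the event that $\nu$ has exactly $j$ prime factors in $\cT(z_i)$ and $d$ has exactly one. Under $\mathbb P^*$ these events are independent, with probabilities $\gg_j1$. If $J$ is large in terms of $\varepsilon$, then
\[
\E^*\Big|\frac1J\sum_{i\le J}\frac{\one_{\mathcal E_i}}{\mathbb P^*(\mathcal E_i)}-1\Big|\le\varepsilon .
\]
By \eqref{eq:basic}, it suffices to prove \eqref{eq:T} with the factor $\one_{\mathcal E_i}/\mathbb P^*(\mathcal E_i)$ inserted, for each $i$.

Fix the part $d'$ of $d$ outside level $i$. Replace $\Pi$ by $\Pi_{d'}$, forget the marks outside level $i$, and divide $t$ by the largest power of $2$ not exceeding $\varphi(d')$. The new process is dominated, and $C$ becomes $2C+1$. We are thus reduced to one level $\cS\cup\cT$. Write $\nu=n\tau$ and $d=e\ell$, where $e\mid n\subset\cS$ and $\ell\mid\tau\subset\cT$. From now on
\[
\bE[G]:=\frac1{ZY\fm_j}\,\E\sum_{\substack{\xi=(t,n\tau)\in\Pi\\0\le t<Y,\ \omega(\tau)=j}}\frac1j\sum_{\ell\mid\tau}\sum_{e\mid n}G,
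\]
where $\fm_j=\fm(\omega(\tau)=j)\gg_j1$, $Z=\sum_{e\subset\cS}1/\varphi(e)\asymp\e^L$, and
\[
L:=\sum_{p\in\cS}\frac1p=0.99\log\log z+o(1).
\]
Here and below $o(1)$ refers to $z\to\infty$ with $\varepsilon$ fixed. The bound \eqref{eq:basic} remains valid for functions of $(e,n)$, with a constant independent of $j$.

\emph{Step 3: good divisors.} Call $(e,n)$ \emph{good} if $|\omega(n)-2L|\le L^{2/3}$, $\omega(e)\ge L-L^{2/3}$, $n\le z^{B/2}$, and
\begin{equation}\label{eq:spread}
2^{-\omega(n)}\#\big\{e'\mid n:\ |\log_2\varphi(e')-\log_2\varphi(e)|\le2C\big\}\le B/\log z .
\end{equation}
The first three conditions fail with probability $O(1/B)+o(1)$, by the inequalities of Chebyshev and Markov. Let $R(n)$ be the mean over $e\mid n$ of the left side of \eqref{eq:spread}. Using a Fej\'er kernel,
\[
R(n)\ll\int_0^1P_n(u)\dd u,\qquad P_n(u):=\prod_{p\mid n}\cos^2\big(\tfrac12u\log(p-1)\big).
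\]
Let $U=2^a/\log z\le1$ with $a\ge0$. Let $\omega_U$ count the prime factors of $n$ exceeding $\e^{1/U}$, and let $L_U\ge0.99\,a\log2-O(1)$ be the sum of $1/p$ over the primes of $\cS$ exceeding $\e^{1/U}$. For $U\le u\le2U$, the sum of $\cos(u\log(p-1))/p$ over these primes is $O(1)$, by the prime number theorem. Hence both $\E^*[2^{\omega_U/2}P_n(u)]$ and $\E^*[2^{-\omega_U/2}]$ are $\ll\e^{(\sqrt2-2)L_U}$. By Cauchy--Schwarz,
\[
\E^*\Big(\log z\int_U^{2U}P_n(u)\dd u\Big)^{1/2}\ll2^{a/2}\e^{(\sqrt2-2)L_U}\ll2^{-a/20}.
\]
Summing over $a$ gives $\E^*(R(n)\log z)^{1/2}\ll1$. So \eqref{eq:spread} fails with probability at most $\E^*\min(1,R(n)\log z/B)\ll\varepsilon$.

By \eqref{eq:basic}, we may restrict \eqref{eq:T} to good pairs, and we may then take $Y\asymp z^{3B}$. For given $n$ and $\ell$, put
\[
\theta_s:=2^{-\omega(n)}\#\{e:\ (e,n)\text{ good},\ s(e\ell)=s\}.
\]
Then $\sum_s\theta_s\le1$, $\theta_s\le B/\log z$, and $\theta_s\neq0$ for only $O(B\log z)$ values of $s$.

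\emph{Step 4: sampling.} Let $\Pi^*$ consist of the points of $\Pi$ with position in $[-Y,2Y]$ and with at least $2L-2L^{2/3}$ primes of $\cS$ in their mark. If $(e,n)$ is good, all but a proportion $o(1)$ of the marks divisible by $e\ell$ have this many primes. By domination, we may replace $b_d(t;\Pi\setminus\xi)$ by $b_d(t;\Pi^*\setminus\xi)$ at a cost $o(1)$.

Put $\Theta=2^{L^{2/3}}$, $\eta=\Theta^{-4}$ and $m=\lceil YZ4^{-L}\Theta^{-3/2}\rceil$. Let $\Sigma$ contain each point of $\Pi^*$ independently with probability $\eta$. Since $2^{\omega(n)}$ has $\fm$-mean $Z$, we have $\E|\Pi^*|\ll YZ4^{-L}\Theta^2$, and so
\begin{equation}\label{eq:small-sample}
\mathbb P(|\Sigma|>m)=o(1).
\end{equation}
For any finite set $\Sigma$ of marked points, define
\[
\beta_s(t,n,\ell;\Sigma):=\frac{\eta^{1-k}}{2^{\omega(n)}}\sum_{\substack{e:\ (e,n)\text{ good}\\ s(e\ell)=s}}b_{e\ell}(t;\Sigma),\qquad
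F_\Sigma(t,n,\ell):=\sum_sH_s(t)\bar\beta_s(t,n,\ell;\Sigma),
\]
where $\bar\beta_s$ is the point of $[-B\theta_s,B\theta_s]$ nearest to $\beta_s$. Thus $|F_\Sigma|\le B$. Including the sampling in $\bE$, the quantity to be estimated is exactly $\bE[\sum_sH_s(t)\beta_s(t,n,\ell;\Sigma\setminus\xi)]$.

We have $|\beta_s-\bar\beta_s|\le\beta_s^2/(B\theta_s)$ when $\theta_s\neq0$. Given $\Pi$, the mean of $\beta_s^2$ is at most
\[
4^{-\omega(n)}\sum_{e,e'}(N_{e\ell}N_{e'\ell})^{k-1}\big(1+\eta^{1-k}N_{e,e'}\big),
\]
where $e,e'$ run over the divisors counted by $\theta_s$, and $N_{e,e'}$ is the number of points counted by both $N_{e\ell}$ and $N_{e'\ell}$. If $e\ne e'$, then $e'\nmid e$ because $\varphi(e)\asymp\varphi(e')$. The common points then lie in a set of measure $\ll\varphi(e)/\varphi([e,e'])\ll1/w$. By domination, replacing each $\beta_s$ by $\bar\beta_s$ costs
\[
\ll\frac1B\Big(1+\frac{\eta^{1-k}}w\Big)+\eta^{1-k}\Theta\,4^{-L}\log z\ll\varepsilon,
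\]
since $4^L\ge(\log z)^{4/3}$. Replacing $\Sigma\setminus\xi$ by $\Sigma$ then costs $O(B\eta)$. It remains to prove that $\bE|F_\Sigma|\ll\varepsilon$.

\emph{Step 5: the sample cannot predict the other points.} Fix $\Sigma,n,\ell$, and let $t$ be uniform in $[0,Y)$. The function $\bar\beta_s$ is constant on dyadic intervals of length $2^s$. So the terms of $F_\Sigma$, in decreasing order of $s$, are martingale differences. By Azuma's inequality,
\[
\mathbb P_t(|F_\Sigma|>\varepsilon)\le2\exp\Big(-\frac{\varepsilon^2}{2B^2\sum_s\theta_s^2}\Big)\le2z^{-2\gamma}.
\]
Let $\cA(t,n):=\{\ell\in\cT:|F_\Sigma(t,n,\ell)|>\varepsilon\}$; it is empty unless $n$ occurs in a good pair. Call $(t,n)$ \emph{heavy} if $\sum_{\ell\in\cA(t,n)}1/\ell>z^{-\gamma}$. For each $n$, the heavy $t\in[0,Y)$ have measure $O(Yz^{-\gamma})$.

The heavy pairs form a union of sets $I\times\{n\}$, where $n\le z^{B/2}$ and $I$ is a dyadic interval of a fixed length $\asymp z^B$. The set $\{(t,n\tau):t\in I,\ \omega(\tau)=j\}$ has measure $|I|\fm(n)\fm_j\ge1$. By domination, the number of points of $\Pi$ in it, divided by its measure, has bounded second moment. In $\bE$ these ratios are weighted by $|I|\fm(n)2^{\omega(n)}/(ZY)$, and the weights sum to at most $1$. Therefore Cauchy--Schwarz gives
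\begin{equation}\label{eq:heavy}
\bE[\one_{\text{heavy}}]\ll z^{-\gamma/2},\qquad\bE[\one_\Omega\one_{n\le z^{B/2}}]\ll\mathbb P(\Omega)^{1/2}\quad\text{for any event }\Omega .
\end{equation}

Call $(t,n\tau)$ \emph{special for $\Sigma$} if $0\le t<Y$, $\omega(\tau)=j$, $(t,n)$ is not heavy, and at least $\varepsilon j/B$ prime factors of $\tau$ lie in $\cA(t,n)$. Then
\[
\bE|F_\Sigma|\ll\varepsilon+B\,\bE[\one_{\text{heavy}}]+B\,\bE[\one_{\text{special}}].
\]
With $a=\lceil\varepsilon j/B\rceil$, the points special for any given set have measure at most $Y(2z^{-\gamma})^a/a!\le Y^{-5}$, by the choice of $j$. Consider tuples of $i+m$ distinct points of $\Pi$, where $i\le m$, whose first $i$ points have position in $[-Y,2Y]$ and whose last $m$ points are special for the set of the first $i$. Since $m\le Y$, domination bounds the expected number of such tuples by
\[
\sum_{i=0}^m(6m)^{i+m}(3Y)^iY^{-5m}\le(m+1)(108\,Y^{-2})^m=o(1).
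\]
With \eqref{eq:small-sample}, this shows that outside an event $\Omega$ of probability $o(1)$, at most $2m$ points of $\Pi$ are special for $\Sigma$. Each has weight at most $4^L\Theta/(ZY\fm_j)$ in $\bE$. By \eqref{eq:heavy},
\[
\bE[\one_{\text{special}}]\ll\Theta^{-1/2}/\fm_j+\mathbb P(\Omega)^{1/2}=o(1).
\]
This proves \eqref{eq:T}, and with it Lemma \ref{lem:flat}. \qed

\section{Proof of Lemma \ref{lem:bridge}}\label{sec:bridge}

Put $y=\e^\cL$, $w=\exp(\cL^{1/100})$, $W=\cL^{A/2}$ and $H=W\log X$. We choose $A$ large and then $\cL_0$ large, so that $w\ge W$. Exponents written $O(1)$ do not depend on $A$. Let $\cS$ be the set of primes in $(w,y]$, so that
\[
L:=\sum_{\ell\in\cS}\frac1\ell=0.99\log\cL+o(1).
\]
Let $\cA$ be the set of squarefree products of at most $2L$ primes of $\cS$, and let $\cB=\{d\in\cA:\omega(d)\ge0.99L\}$.

Write $q=q_0d$, where $d$ is composed of primes of $\cS$ and $q_0$ is coprime to them. The sum of $1/q_0$ over such $q_0\le Q$ is $O(\e^{-L}\log Q)$. By Chernoff's bound, the sum of $1/d$ over $d\notin\cB$ is $O(\e^L\cL^{-c})$. Also $\log Q\ge\cL^2$. So the $q$ with $d\notin\cB$ or $q_0>Qy^{-2L}$ contribute $O(\cL^{-c})$ to $E(W^2)$. Fix $q_0\le Qy^{-2L}$, and put $\kappa_0=q_0/\varphi(q_0)$.

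For $e\in\cA$, let $T_e$ be the power of $2$ in $[He,2He)$, and let $Y=\max_eT_e$. A \emph{cell} is a pair $c=(e,J)$, where $J$ is one of the consecutive intervals of length $T_e$ that partition $\{1,\dots,Y\}$. The number of cells is $N\ll Y\e^L/H\ll y^{3L}$. Let $n_0$ be a uniformly chosen integer in $[X/q_0,2X/q_0]$, and define
\[
a(n):=\frac{\log X}{\kappa_0}\one_{q_0(n_0+n)+1\text{ prime}},\qquad
\Psi_d(n):=\prod_{\ell\mid d}\big(\one_{\ell\mid n_0+n}-c_\ell\big),\qquad c_u:=\prod_{\ell\mid u}\frac1{2\ell-3}.
\]
We shall prove that
\begin{equation}\label{eq:centered}
\E_{n_0}\sum_{(d,J):\,d\in\cB}\Big|\sum_{n\in J}a(n)\Psi_d(n)\Big|\ll Y\e^{0.95L}.
\end{equation}

Let us first deduce the lemma. Put $\Delta(e,J)=\sum_{n\in J}a(n)\one_{e\mid n_0+n}-|J|/\varphi(e)$. For an interval $J$ with $|J|\ge e$,
\[
\E_{n_0}|\Delta(e,J)|=\frac{|J|}{\varphi(e)}\big(\cD(q_0e,q_0|J|)+O(X^{-1/2})\big).
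\]
Expanding $\Psi_d$ gives
\[
\sum_{n\in J}a(n)\Psi_d(n)=\sum_{eu=d}(-1)^{\omega(u)}c_u\Delta(e,J)+O\big(2^{-\omega(d)}|J|/d\big).
\]
Isolate the term $u=1$, sum over cells, and use \eqref{eq:centered}. This gives
\[
\sum_{d\in\cB}\frac{\cD(q_0d,q_0T_d)}d\ll\e^{0.95L}+\sum_{eu\in\cB,\ u>1}\frac{c_u}e\,\cD(q_0e,q_0T_{eu}).
\]
Since $u>1$ forces $u>w$, \eqref{eq:mono} shows that
\begin{align*}
\cD(q_0e,q_0T_{eu})&\le\cD(q_0e,\sqrt w\,q_0e\log X)+O(w^{-1/2}),\\
\cD(q_0d,W^2q_0d\log X)&\le\cD(q_0d,q_0T_d)+O(1/W).
\end{align*}
Now sum over $q_0$ with weight $1/(q_0\log Q)$, and use $\sum_uc_u\ll\cL$. We get $E(W^2)\ll\cL^{-c}+\cL E(\sqrt w)$, as required.

\emph{Step 1: a random model.} Let $r=2\lceil5\cL L\rceil$ and $R=X^{1/(rL^2)}$. Then $N^{1/r}\ll1$. We temporarily replace the residues of $n_0$ modulo the primes $w<p\le R$ by independent uniform residues $\bn=(n_p)$. Write $e\mid\bn+n$ if $p\mid n_p+n$ for all $p\mid e$, and let $\omega_n$ be the number of $\ell\in\cS$ dividing $\bn+n$. Say that $p$ \emph{kills} $n$ if $p\mid q_0(n_p+n)+1$. Say that $n\in c=(e,J)$ if $n\in J$ and $e\mid\bn+n$.

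For $y\le v\le R$, let $g_v(n)=2^{-\omega_n}$ if no prime in $(w,v]$ kills $n$, and let $g_v(n)=0$ otherwise. Define positive semidefinite matrices
\[
G_v(c,c'):=\sum_{n\in c\cap c'}g_v(n),\qquad M_v\big((d,J),(d',J')\big):=\sum_{n\in J\cap J'}g_v(n)\Psi_d(n)\Psi_{d'}(n)\quad(d,d'\in\cB).
\]
Then $M_v=U^{\mathsf T}G_vU$, where $U((e,J'),(d,J))=(-1)^{\omega(u)}c_u$ if $d=eu$ and $J'\subset J$, and the other entries vanish. The absolute row and column sums of $U$ are $O(\e^L)$ and $O(4^L)$. So $U$, and the matrix of its absolute values, have squared norm $O(\cL^3)$.

An integer $n$ lies in at most $2^{\omega_n}$ cells, and hence
\begin{equation}\label{eq:rows}
g_v(n)\,\#\{c:n\in c\}\le1 .
\end{equation}
A cell $(e,J)$ contains $O(H)$ integers. If $p\nmid e$, then $O(H/p+1)=O(H/W)$ of them lie in a given class modulo $p$. In particular, the row sums of $G_v$ are $O(H)$.

The constants $c_\ell$ were chosen so that
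\[
\E[g_y(n)\Psi_d(n)\Psi_{d'}(n)]=\one_{d=d'}\prod_{\ell\in\cS}\Big(1-\frac3{2\ell}\Big)\prod_{\ell\mid d}c_\ell(1-c_\ell).
\]
Thus $\E M_y$ is diagonal, and
\begin{equation}\label{eq:mean}
\|\E M_y\|\ll H\e^{-3L/2}2^{-0.99L}\ll H\e^{-2.18L}.
\end{equation}

\emph{Step 2: concentration.} We claim that
\begin{equation}\label{eq:conc}
\big(\E\|G_y-\E G_y\|^r\big)^{1/r}\ll\cL^{O(1)}HW^{-1/2}.
\end{equation}
For $f\in\cA$, let $G^f$ retain the entries of $G_y$ with $(e,e')=f$. It is supported on cells with $f\mid e$, and each $e$ has at most $4^L$ divisors. So $\|G_y-\E G_y\|\le4^L\max_f\|G^f-\E G^f\|$. As $|\cA|^{1/r}\ll1$, it suffices to prove \eqref{eq:conc} for each $G^f$.

Condition on the $n_p$ with $p\mid f$. The interval $J\cap J'$ is empty or has length at least $Hf$. So the conditioning changes each entry of $\E G^f$ by a factor $1+O(1/H)$, and changes the matrix by $O(1)$ in norm. We apply Lemma \ref{lem:matrix} to the other variables.

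Let $p\in\cS$ with $p\nmid f$, and let $g^{(p)}$ be $g_y$ with the factor at $p$ omitted. As $p$ divides at most one of $e,e'$, we can write
\[
G^f=(\text{a matrix independent of }n_p)-P_p+S_p+S_p^{\mathsf T}.
\]
Here $S_p$ consists of the entries with $p\mid e$. The matrix $P_p$ is supported on $p\nmid ee'$, $(e,e')=f$, where its entries are $\sum_{n\in c\cap c'}(g^{(p)}(n)-g_y(n))\ge0$; only two classes modulo $p$ contribute.

As in \eqref{eq:rows}, the row sums of $P_p$ are $O(H/W)$, and they are $O(H/p)$ on average over $n_p$. Hence $\|P_p\|\ll H/W$ and $\|\sum_p\E_pP_p^2\|\ll LH^2/W$. The row and column sums of $S_p$ are $O(H)$ and $O(H/W)$, so $\|S_p\|^2\ll H^2/W$. Put $S_p^\circ=S_p-\E_pS_p$. Since $S_p^\circ S_p^{\circ\mathsf T}$ is supported on cells with $p\mid e$, we also have $\|\sum_p\E_pS_p^\circ S_p^{\circ\mathsf T}\|\ll LH^2/W$. The square of $S_p^\circ+S_p^{\circ\mathsf T}$ is $S_p^\circ S_p^{\circ\mathsf T}+S_p^{\circ\mathsf T}S_p^\circ$. So \eqref{eq:conc} will follow from Lemma \ref{lem:matrix} once we show, for every $\bn$ and every unit vector $\mathbf v$, that
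\begin{equation}\label{eq:ls}
\sum_p\E_p\|S_p^\circ\mathbf v\|^2\ll\cL^{O(1)}H^2/W .
\end{equation}

The entry of $S_p\mathbf v$ at the cell $(pe_1,J)$ is $\frac12\sum_{n\in J,\ p\mid\bn+n}V_{p,e_1}(n)$, where
\[
V_{p,e_1}(n):=\one_{e_1\mid\bn+n}\,g^{(p)}(n)\sum_{\substack{c'=(e',J')\ni n\\(e_1,e')=f,\ p\nmid e'}}\mathbf v_{c'}
\]
does not depend on $n_p$. Hence the left side of \eqref{eq:ls} is at most $\sum_{e_1}\sum_p\mathcal Q_p(V_{p,e_1})$, where
\[
\mathcal Q_p(V):=\frac1{p^2}\sum_{|J|=T_{pe_1}}\ \sum_{b=1}^{p-1}\Big|\sum_{n\in J}V(n)\e^{2\pi ibn/p}\Big|^2 .
\]
Let $V$ be supported on a progression modulo $e_1$, which has $O(Hp)$ terms in each $J$. Then $\mathcal Q_p(V)\ll(H/w)\|V\|^2$. The primes with a given value of $T_{pe_1}$ lie in a dyadic range $[P,2P)$, and the large sieve bounds their total contribution by $O((1+H/P)\|V\|^2)$. So $\sum_p\mathcal Q_p(V)\ll(\cL+H/w)\|V\|^2$.

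To use this we remove the dependence of $V_{p,e_1}$ on $p$. Define $V_{e_1}$ in the same way, with $g_y$ in place of $g^{(p)}$ and without the condition $p\nmid e'$. Then $V_{p,e_1}(n)=V_{e_1}(n)$ unless $p\mid\bn+n$ or $p$ is the only prime of $\cS$ killing $n$. This leaves at most $\omega_n+1$ primes. Both functions are bounded by $2^{1-\omega_n}\sum_{c'\ni n}|\mathbf v_{c'}|$. Since $\omega(e)\le2L$ on $\cA$, the number of cells containing $n$ is at most $4^L(3/2)^{\omega_n}$. By Cauchy--Schwarz,
\[
\sum_{e_1}\Big(\|V_{e_1}\|^2+\sum_p\|V_{p,e_1}-V_{e_1}\|^2\Big)\ll16^L\sum_n(\omega_n+1)\Big(\frac9{16}\Big)^{\omega_n}\sum_{c'\ni n}\mathbf v_{c'}^2\ll16^LH .
\]
This proves \eqref{eq:ls}, and so \eqref{eq:conc}. For $A$ large, \eqref{eq:mean} and \eqref{eq:conc} give
\begin{equation}\label{eq:My}
(\E\tr M_y^r)^{1/r}\ll H\e^{-2.18L}.
\end{equation}

\emph{Step 3: sifting by the primes in $(y,R]$.} Let $B_v$ denote either $M_v$ or $G_v$, and put $m_v=(\E\tr B_v^r)^{1/r}$. When $v$ passes a prime $p\nmid q_0$, the current matrix $B$ becomes $B-P$, where $P$ is the contribution of the integers killed by $p$. We have $0\preceq P\preceq B$ and $\E_pP=B/p$, and \eqref{eq:rows} gives $\|P\|\ll\cL^3(H/p+1)$.

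For $0\le t\le1$, diagonalizing $B-tP$ shows that
\[
\frac{\mathrm d^2}{\mathrm dt^2}\tr(B-tP)^r\le r^2\tr\big((B-tP)^{r-2}P^2\big)\le r^2\|P\|\tr\big((B-tP)^{r-2}P\big)\le r^2\|P\|\tr(B^{r-2}P).
\]
The last step uses the convexity of $\tr(B-tP)^{r-1}$. By Taylor's formula,
\[
\E_p\tr(B-P)^r\le\Big(1-\frac rp\Big)\tr B^r+O\Big(\frac{r^2\cL^3}p\Big(\frac Hp+1\Big)\tr B^{r-1}\Big).
\]
By H\"older's inequality and $N^{1/r}\ll1$, it follows that $m_p\le(1-1/p)m_{p-}+O(r\cL^3(H/p+1)/p)$, where $m_{p-}$ is the value just before $p$. Iterating,
\[
m_R\ll\delta m_y+r\cL^3\Big(1+\frac{\delta H}y\Big),\qquad\delta:=\prod_{\substack{y<p\le R\\p\nmid q_0}}\Big(1-\frac1p\Big)\ll\frac{\kappa_0\cL^2L^3}{\log X}.
\]
Since $\cL^2L^3\ll\e^{2.03L}$, \eqref{eq:My} and the bound $\|G_y\|\ll H$ yield
\begin{equation}\label{eq:MR}
(\E\tr M_R^r)^{1/r}\ll\kappa_0W\e^{-L/10},\qquad(\E\tr G_R^r)^{1/r}\ll\kappa_0W\cL^3 .
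\end{equation}

\emph{Step 4: return to the integers.} Expand $\tr M_R^r=\tr(G_RUU^{\mathsf T})^r$ as a linear combination of the functions $\prod_{i\le r}g_R(k_i)\one_{k_i\in c_i\cap c_i'}$, where $1\le k_i\le Y$. The absolute values of the coefficients sum to $X^{o(1)}$. Each function has the form $\prod_ph_p(n_p)$ with $0\le h_p\le1$. Moreover $h_p=1$ outside at most $2r$ classes, unless $p$ divides $\prod_ie_ie_i'\le y^{4rL}=X^{o(1)}$.

Fix $n_0$ modulo these last primes. Write each other $h_p$ as a convex combination of indicator functions of complements of at most $2r$ classes. Apply Lemma \ref{lem:fundamental} with $\kappa=2r$, $K_0=\e^{O(r)}$ and level $X^{1/4}$. It shows that the mean of each function over $n_0$ is $1+O(\e^{-rL^2/5})$ times its mean in the model, plus $O(X^{-1/3})$. Therefore
\[
\E_{n_0}\tr M_R^r\le\E\tr M_R^r+\e^{-rL^2/5}O(\cL^3)^r\,\E\tr G_R^r+o(1),
\]
and \eqref{eq:MR} gives $\E_{n_0}\|M_R\|\ll\kappa_0W\e^{-L/10}$.

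For suitable signs, the sum in \eqref{eq:centered} equals $\sum_na(n)F(n)$, where $F=\sum_{(d,J)}\pm\one_J\Psi_d$. Since $a(n)2^{-\omega_n}\le\kappa_0^{-1}g_R(n)\log X$,
\[
\E_{n_0}\sum_na(n)2^{-\omega_n}F(n)^2\le\frac{N\log X}{\kappa_0}\,\E_{n_0}\|M_R\|\ll Y\e^{0.9L}.
\]
On the other hand, $\E_{n_0}\sum_na(n)2^{\omega_n}\ll Y\e^L$. To see this, write $2^{\omega_n}$ as a sum over divisors $e$; use Brun--Titchmarsh for $e\le\sqrt X$, and Rankin's trick with exponent $1/\cL$ for $e>\sqrt X$. Now \eqref{eq:centered} follows by Cauchy--Schwarz. \qed

\section{Proof of Lemma \ref{lem:long}}\label{sec:long}

Put $H=\exp(\frac12\fL^5)\log X$, $h=Hq$, $Y=(QH)^3$ and $w=\exp(\fL^3)$. Note that $\log Y\ll(\log X)^{1/3}$. By \eqref{eq:typical}, at a cost $O(1/\log X)$ we may restrict all sums over $q$ to those with
\[
\omega(q)\le10\fL,\qquad q_w\le\exp(\fL^4).
\]
For a sequence $f$, define
\[
\Delta_f(x;q,a):=\frac1h\sum_{\substack{x<n\le x+h\\n\equiv a\,(q)}}f(n)-\frac1Y\sum_{\substack{x<n\le x+Y\\n\equiv a\,(q)}}f(n),\qquad
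[f]:=\E_q\,\varphi(q)\log X\ \E_x|\Delta_f(x;q,1)| .
\]
Lemma \ref{lem:grh} for boxes of order $1$ gives $\cD(q,Y)\ll1/\log X$. So it suffices to prove that $[\one_{\text{primes}}]\ll(\log X)^{-1/20}$.

\emph{Step 1: decomposition.} Let $z$ be the power of $2$ in $(\frac12X^{1/\fL},X^{1/\fL}]$. Let $f^\pm(n)=\sum_{b\mid n}\lambda_b^\pm$ be given by Lemma \ref{lem:fundamental}, with $\kappa=1$ and level $X^{1/10}$. On $(X,3X]$,
\[
\one_{\text{primes}}=f^+-\sum_{2\le k\le2\fL}\frac1{k!}\sum_{f\text{ of order }k}f+O\big(f^+-f^-+\one_{p^2\mid n\text{ for some }p>z}\big),
\]
where the inner sum is over boxes indexed by tuples $(M_1,\dots,M_k)$ of powers of $2$ with $M_i\ge z$. There are $\lesssim1$ such boxes. We bound the error term trivially, by its sum over $n\equiv1\pmod q$; its contribution is $O(\fL\e^{-\fL/10})$. Put $Z=\exp((\log X)^{3/4})$. By Brun--Titchmarsh, the boxes of order $2$ with $M_1,M_2>\sqrt X/Z$ contribute $O(\log Z/\log X)$ in total, and we discard them.

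To treat $f^+$, let $h'\in\{h,Y\}$. For $(b,q)=1$, put
\[
r_b(x)=\#\{x<n\le x+h':\ b\mid n,\ n\equiv1\ (\mathrm{mod}\ q)\}-h'/(bq).
\]
Let $g=(b,b')$. Over a full period, and given $x$ modulo $gq$, the functions $r_b$ and $r_{b'}$ are independent with means $(g/b)r_g$ and $(g/b')r_g$. The mean of $r_g^2$ is at most $h'/(gq)$. Thus $|\E_xr_br_{b'}|\le gh'/(bb'q)+O(X^{-1/2})$. Summing over $b,b'\le X^{1/10}$ gives $[f^+]\ll(\log X)^3H^{-1/2}$.

Each remaining box has the form $f=\alpha*\beta$. Here $\alpha$ is the indicator function of the primes in $(M,2M]$, with $z\le M\le\sqrt X/Z$. The sequence $\beta\lesssim1$ is supported on $[1,JM]$, for an integer $J\ge Z^2$ with $JM^2\lesssim X$. By Cauchy--Schwarz, it suffices to prove that
\begin{equation}\label{eq:S}
S:=\sum_qq\int_\R\Delta_f(x;q,1)^2\dd x\lesssim Xw^{-1/4}.
\end{equation}

\emph{Step 2: comparison with an average over classes.} Let
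\[
S':=\sum_qq_w\sum_{\substack{a\bmod q\\a\equiv1\,(q_w)}}\int_\R\Delta_f(x;q,a)^2\dd x .
\]
Since $f$ has order at least $2$, the function $\tilde f$ is Lipschitz with constant $\lesssim1/X$. So Lemma \ref{lem:grh} gives $\sum_{a\bmod q}\int\Delta_f(x;q,a)^2\dd x\lesssim X/h$, and hence $S'\ll X/w$. Opening the squares,
\[
S-S'=\sum_q\ \sum_{n_1\equiv n_2\,(q)}f(n_1)f(n_2)\,\Phi_q(n_1-n_2)\Big(\one_{n_2\equiv1\,(q)}-\frac{q_w}q\one_{n_2\equiv1\,(q_w)}\Big),
\]
where $\Phi_q$ is even and $|\Phi_q(D)|\le(q/h)\one_{|D|\le h}+3(q/Y)\one_{|D|\le Y}$. In particular,
\begin{equation}\label{eq:kernel}
\sum_{q\mid D}|\Phi_q(D)|\ll1,\qquad\sum_{D\in\mathcal X}|\Phi_q(D)|\ll w^{-1/2}\quad\text{if $\mathcal X$ is $q\sqrt w$-separated}.
\end{equation}
The terms $n_1=n_2$ contribute $\lesssim X/H$.

\emph{Step 3: a graph on fractions.} A \emph{vertex} is a reduced fraction $v=n/m$ with $m$ a prime in $(M,2M]$. An \emph{edge of modulus $q$} joins $v$ to $v'=n'/m'$ if $D=mn'-m'n$ satisfies $q\mid D$ and $0<|D|\le Y$. Given $v$ and $D$, there is at most one $v'$, since $m'$ is determined modulo $m$. Write $n_1=mn'$ and $n_2=m'n$. As $0<|D|<M$ forces both fractions to be reduced, the terms $n_1\ne n_2$ contribute
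\begin{equation}\label{eq:edges}
2\sum_{\text{edges}}\beta(n)\beta(n')\,\Phi_q(D)\Big(\one_{m'n\equiv1\,(q)}-\frac{q_w}q\one_{m'n\equiv1\,(q_w)}\Big).
\end{equation}
Only vertices in $[0,J]$ matter. Translation by an integer $j$ preserves edges and $D$. It turns the first congruence into
\begin{equation}\label{eq:active}
m'(n+jm)\equiv1\pmod q,
\end{equation}
which holds for exactly one class of $j$ modulo $q$.

Call $(v,q)$ \emph{bad} if, for some prime $p\mid q$ with $p>w$ and some $1\le b\le\sqrt w$, the number $b(q/p)\bar n/m$ is within $1/w$ of an integer. Here $n\bar n\equiv1\pmod m$. Badness is invariant under translation. For given $m$ and $q$, it holds for a proportion $\lesssim w^{-1/2}$ of the classes $n$ modulo $m$. Summing first over translates and then using \eqref{eq:kernel}, we see that the edges with a bad endpoint contribute $\lesssim w^{-1/2}M^2J\sum_q1/q\lesssim Xw^{-1/2}$ to \eqref{eq:edges}. We delete them.

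The remaining edges have the following property. Fix $v$, $q$, a prime $p\mid q$ with $p>w$, and $j$ modulo $p$. Then
\begin{equation}\label{eq:separated}
\text{the values of $D$ for which \eqref{eq:active} holds modulo $p$ are $q\sqrt w$-separated.}
\end{equation}
Indeed, suppose that two such edges lead to denominators $m'$ and $m''$, with $D'-D''=qb>0$. Then $m''-m'=pt$ with $|t|<m/w$. Also $qb\equiv(m''-m')n\pmod m$, so that $b(q/p)\bar n\equiv t\pmod m$. Since $(v,q)$ is not bad, $b>\sqrt w$.

Partition $[0,1)$ into $O(M^2/Y)$ intervals $I$ of length at most $Y/M^2$. Distinct vertices are at least $1/(4M^2)$ apart, and an edge has length at most $Y/M^2$. So the edges whose smaller endpoint lies in $I$ involve $O(Y)$ vertices. Let $A_I(j)$ be the symmetric matrix on these vertices to which such an edge contributes $\Phi_q(D)$ when \eqref{eq:active} holds. Define $\bar A_I(j)$ in the same way, an edge contributing $(q_w/q)\Phi_q(D)$ when \eqref{eq:active} holds modulo $q_w$. What remains of \eqref{eq:edges} is
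\begin{equation}\label{eq:blocks}
\lesssim Y\sum_I\sum_{0\le j<J}\|A_I(j)-\bar A_I(j)\| .
\end{equation}

\emph{Step 4: the norm of a block.} Fix $I$, and put $r=2\lceil\log Y\rceil$. First let $j$ be uniform modulo the least common multiple of the integers up to $Q$. Its prime power components $j_p$ are independent, and $\bar A_I$ is the mean of $A_I$ over the $j_p$ with $p>w$.

We need a moment bound. Suppose that for each $b\le Q$ with $\omega(b)\le10\fL$ we are given a function $u_b\ge0$ on $\mathbb Z/b\mathbb Z$ whose values sum to at most $1$. Then
\begin{equation}\label{eq:moment}
\Big(\E\Big(\sum_bu_b(j)\Big)^r\Big)^{1/r}\lesssim1 .
\end{equation}
To see this, expand the power and treat the factors in turn. If $B$ is the least common multiple of the previous moduli, the mean of $u_b(j)$ given $j$ modulo $B$ is at most $(b,B)/b$. The integer $B$ has $O(r\log Q)$ prime power divisors, so $(b,B)$ takes $O(r\log Q)^{10\fL}\lesssim1$ values. Each value contributes $O(\log Q)$ to $\sum_b(b,B)/b$.

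For $p>w$, let $R_p(v)$ be the sum of $|\Phi_q(D)|$ over the edges at $v$ that have $p\mid q$ and satisfy \eqref{eq:active}. Apply \eqref{eq:moment} with $b$ the part of $q$ prime to $p$; each $b$ arises from $O(\log Q)$ moduli. By \eqref{eq:kernel} and \eqref{eq:separated},
\[
\big(\E[R_p(v)^r\mid j_p]\big)^{1/r}\lesssim w^{-1/2},\qquad\big(\E(\E_pR_p(v))^r\big)^{1/r}\lesssim1/p .
\]
Let $R^*$ be the maximum of $R_p(v)$ over all $p$, all $v$, and all replacements of the coordinate $j_p$. There are $O(Q^2Y)$ choices, so $(\E R^{*r})^{1/r}\lesssim w^{-1/2}$.

Only edges with $p\mid q$ depend on $j_p$. Writing $A_p^\circ=A_I-\E_pA_I$, we get from Schur's test
\[
\|A_p^\circ\|\le2R^*,\qquad\big\|\E_p[(A_p^\circ)^2]\big\|\le R^*\max_v\E_pR_p(v).
\]
Apply Lemma \ref{lem:matrix} conditionally on the $j_p$ with $p\le w$. With the inequalities of H\"older and Minkowski, it gives
\[
\big(\E\tr(A_I-\bar A_I)^r\big)^{1/r}\lesssim w^{-1/4}.
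\]

Finally, $\tr(A_I-\bar A_I)^r$ is a linear combination of indicator functions of residue classes to moduli at most $Q^r$. The absolute values of the coefficients sum to $Y^{O(r)}$. So its mean over $0\le j<J$ differs from its expectation by at most $Y^{O(r)}/J$. This is less than $w^{-r}$, because $r\log Y\ll(\log X)^{2/3}$ and $\log J\ge(\log X)^{3/4}$. Hence \eqref{eq:blocks} is $\lesssim M^2Jw^{-1/4}\lesssim Xw^{-1/4}$. This proves \eqref{eq:S}, and with it Lemma \ref{lem:long}. \qed

\end{document}
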